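# CURVES OF LARGE GENUS OVER THE FIELD WITH TWO ELEMENTS AND THEIR NUMBER

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that the number of smooth projective curves of genus $g$ over $\mathbb F_2$ is at most $g^{(\log_3 8+o(1))g}$, where $\log_3 8=1.892\ldots$

The Euler characteristic of the moduli space of curves has absolute value $g^{(2+o(1))g}$. Thus, there is superexponential cancellation in the Lefschetz trace formula for $\mathcal M_g$ over $\mathbb F_2$.

## INTRODUCTION

Let $N_q(g)$ be the number of isomorphism classes of smooth, projective, geometrically connected curves of genus $g$ over $\mathbb F_q$. For fixed $g\ge 3$ and large $q$, it is asymptotic to $q^{3g-3}$. For fixed $q$ and large $g$, even the order of magnitude of its logarithm is unknown. Hyperelliptic curves give a lower bound of size about $q^{2g}$. De Jong and Katz [7] proved an upper bound of the form $g^{O_q(g)}$. Related questions are discussed in [1] and [12].

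The natural tool for this problem is the trace formula on the moduli stack $\mathcal M_g$. Estimating each Frobenius eigenvalue separately yields
$$N_q(g)\ \le\ g^{(2+o(1))g},$$
which is the best upper bound that I know of (see Section 5.1). This argument cannot lower the constant $2$, because Harer and Zagier [9] showed that the Euler characteristic of $\mathcal M_g$ is already of this size. The heuristic of Achter, Erman, Kedlaya, Wood, and Zureick-Brown [1] for point counts on random curves assumes that the unstable cohomology, which accounts for this growth, contributes negligibly to the trace. To my knowledge, superexponential cancellation in this trace had not been established over any finite field.

We will establish it over $\mathbb F_2$, by proving
$$N_q(g)\ \le\ g^{(3\log_3 q+o(1))g}.$$
For $q=2$, the constant is smaller than $2$, because $2^3<3^2$. This falls short of determining the growth of $N_q(g)$. Whether that growth is exponential remains open, and for $q\geq 3$ our estimate is weaker than the cohomological one.

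The proof does not use the moduli space. On each curve, we choose about $\log_3 g$ functions of degree about $g$, and we record three Taylor coefficients of each at one closed point of degree about $g$. A determinant argument shows that few curves can have the same record.

Describing a field by several small generators is an idea of Ellenberg and Venkatesh [8]. Couveignes [5] and Lemke Oliver and Thorne [11] combined it with polynomial interpolation. The determinant argument is a version of the method of Bombieri and Pila [4], in the non-archimedean form due to Heath-Brown [10]. We will compare these works with ours in the last section.

**Notation.** We set $k:=\mathbb F_q$ and fix an algebraic closure $\bar k$, containing all the fields $\mathbb F_{q^n}$. The automorphism $a\mapsto a^q$ of $\bar k$ is denoted by $\varphi$. It acts on points coordinatewise and on power series coefficientwise. A *curve* is smooth, projective, and geometrically connected over $k$. The residue field of a closed point $x$ is $\kappa(x)$. For a divisor $D$, we view $H^0(D)$ as a space of rational functions. From Section 1 on, the constants implied by $O(\cdot)$ are absolute.

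## 1. Preliminaries

1.1. **Closed points.** By the Weil bound, a curve of genus $g$ has a closed point of degree $a$ whenever
$$2g+1\ \le\ q^{(a-1)/2}\,(q^{1/2}-1),$$
see [14], Corollary 5.2.10.

1.2. **Kronecker substitution.** The following classical device will replace general position arguments, which are not available over a small field.

**Lemma 1.2.1.** *Let $\Phi$ be a non-zero polynomial over $\bar k$ in variables $Y_{j,i}$, $1\le j\le r$, $0\le i<M$, of degree less than $q^f$ in each of them. Let $U\subset\bar k$ have at least $q^{fM}$ elements. Then, there are $u_1,\dots,u_r\in U$, such that $\Phi$ does not vanish at the point $Y_{j,i}=\varphi^{fi}(u_j)$.*

*Proof.* Substitute $Y_{j,i}=T_j^{q^{fi}}$. By the uniqueness of expansions in base $q^f$, distinct monomials of $\Phi$ remain distinct. We get a non-zero polynomial of degree less than $q^{fM}$ in each $T_j$. It cannot vanish on all of $U^r$. $\square$

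1.3. **Weighted interpolation.** Fix positive integers $s$, $S$, $v_1,\dots,v_s$, and $w_1,\dots,w_s$. Put
$$e_j:=v_jw_j,\qquad c_j:=e_1+\dots+e_j,\qquad c_0:=0,\qquad c:=c_s.$$
We give the variable $X_j$ the weight $w_j$. The *weighted degree* of a polynomial refers to these weights.

Let $0\le j\le s$. For $\gamma\in\bar k^{\,j}$ and $\sigma\in\mathbb Z$, let $\mathfrak a_\sigma(\gamma)\subset\bar k[X_1,\dots,X_j]$ be the ideal generated by the products
$$(X_1-\gamma_1)^{a_1}\cdots(X_j-\gamma_j)^{a_j}\qquad\text{with}\qquad e_1a_1+\dots+e_ja_j\ \ge\ \sigma .$$
The products with $\sum e_la_l<\sigma$ form a basis of the quotient by this ideal. In particular, the quotient is zero for $\sigma\le0$.

A finite family $(\gamma^i)_{i\in I}$ of points of $\bar k^{\,j}$ will be called *independent*, if, for every $\sigma\le S$, the polynomials of weighted degree less than $\sigma+c_j$ surject onto
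$$\bigoplus_{i\in I}\ \bar k[X_1,\dots,X_j]/\mathfrak a_\sigma(\gamma^i).$$
Taking $\sigma=1$, we see that the members of an independent family are distinct. Applying $\varphi$ to all members preserves independence. For $j=0$, a family with at most one member is independent.

**Lemma 1.3.1.** *Let $1\le j\le s$, and let $\gamma^i=(\beta^i,y^i)\in\bar k^{\,j-1}\times\bar k$, $i\in I$. Suppose that the $y^i$ take at most $v_j$ values and that, for each value $y$, the family $(\beta^i)_{i:\,y^i=y}$ is independent. Then, $(\gamma^i)_{i\in I}$ is independent.*

*Proof.* Let $G(X_j):=\prod_y(X_j-y)$, where $y$ runs through the distinct values. Let $L_y(X_j)$ be the corresponding Lagrange polynomials. The weighted degrees of $G$ and $L_y$ are at most $e_j$.

Fix $\sigma\le S$, and let $T$ be the direct sum in the definition of independence. It has the finite filtration $T\supset GT\supset G^2T\supset\cdots$. On the $i$-th summand, $G$ is $X_j-y^i$ times a unit. Hence,
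$$G^aT/G^{a+1}T\ \cong\ \bigoplus_{i\in I}\ \bar k[X_1,\dots,X_{j-1}]/\mathfrak a_{\sigma-ae_j}(\beta^i).$$
For $Q\in\bar k[X_1,\dots,X_{j-1}]$, look at the class of $G^aL_yQ$ in this quotient. In the summands with $y^i=y$, it is $Q$ times the non-zero constant $G'(y)^a$. In the other summands, it is zero.

By assumption, these classes span $G^aT/G^{a+1}T$, as $y$ varies and $Q$ runs through the polynomials of weighted degree less than $\sigma-ae_j+c_{j-1}$. For such a $Q$, the weighted degree of $G^aL_yQ$ is less than $\sigma+c_j$. The assertion follows. $\square$

Induction on $j$ gives the familiar fact that one can interpolate on grids.

**Corollary 1.3.2.** *Let $V_l\subset\bar k$ have at most $v_l$ elements, $l=1,\dots,j$. Then, any family of distinct points of $V_1\times\dots\times V_j$ is independent.*

1.4. **An effective openness property.** Set $\Delta:=S^{s+1}(S+c)$.

**Lemma 1.4.1.** *Let $(\gamma^i)_{i\in I}$ be an independent family in $\bar k^{\,j}$. There is a polynomial $\Phi$ on $(\bar k^{\,j})^I$, of degree at most $\Delta$ in each coordinate, which does not vanish at $(\gamma^i)_{i\in I}$, and such that every family at which it does not vanish is independent.*

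*Proof.* For $1\le\sigma\le S$, write down the matrix of the interpolation map, with the coordinates of the points as indeterminates. Its columns correspond to the monomials of weighted degree less than $\sigma+c_j$. Its rows correspond to Taylor coefficients at the points.

There are at most $S^s$ rows for each point. The entries in these rows involve only the coordinates of that point, and they have degree at most $S+c$. Choose a minor which uses all rows and does not vanish at the given family. Its degree in each coordinate is at most $S^s(S+c)$. Let $\Phi$ be the product of these minors for $\sigma=1,\dots,S$. $\square$

## 2. The counting problem

2.1. **Framed curves.** We keep the data of Section 1.3 and fix two more integers $n>h\ge3$. A *framing* of a curve $C$ consists of

- closed points $x$ and $x'$ of degrees $n$ and $h$, respectively, and a $k$-isomorphism $\kappa(x)\cong\mathbb F_{q^n}$,
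- a rational function $t$ whose divisor of zeros is $x$ and whose divisor of poles is $D+x'$, with $D$ effective,
- functions $z_j\in H^0(w_jD)$, $j=1,\dots,s$.

The $z_j$ are regular at $x$ and define a point $\gamma:=(z_1(x),\dots,z_s(x))\in(\mathbb F_{q^n})^s$. We require that the family $(\varphi^i\gamma)_{i\in\mathbb Z/n\mathbb Z}$ be independent.

2.2. **Jets.** The function $t$ has degree $n$ and is a uniformizer at $x$. The framing thus identifies the completed local ring at $x$ with $\mathbb F_{q^n}[[t]]$. The *jet* of the framed curve is
$$\bigl(z_j \bmod t^{e_j}\bigr)_{j=1,\dots,s}\ \in\ \prod_{j=1}^s\mathbb F_{q^n}[t]/(t^{e_j}).$$
There are at most $q^{nc}$ possible jets.

*Remark* 2.2.1. For a framed curve, the homomorphism $k(t)[X_1,\dots,X_s]\to k(C)$, $X_j\mapsto z_j$, is surjective. Indeed, its image is a subfield. Expansion at $x$, followed by $\varphi^i$, gives $n$ embeddings of this subfield into $\bar k((t))$ over $k(t)$. They are distinct, because the points $\varphi^i\gamma$ are. Since $[k(C):k(t)]=n$, the subfield is all of $k(C)$.

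## 3. The main result

**Theorem.** *There are absolute constants $A$ and $g_0$, such that, for every prime power $q$ and every $g\ge g_0$,*
$$\log_q N_q(g)\ \le\ 3g\log_3 g+A\,g\sqrt{\log g}.$$
*In particular, $N_2(g)\le g^{(\log_38+o(1))g}$, and $N_2(g)\le g^{1.893\,g}$ for all sufficiently large $g$.*

## 4. Proof of the main result

We will choose the numerical data in such a way that every curve of genus $g$ has a framing and that few curves share a jet.

4.1. **The parameters.** Let $g$ be large. Let $p_1,\dots,p_b$ be the first $b$ primes, where $b$ is minimal with
$$f:=p_1\cdots p_b\ \ge\ (\log g)^3.$$
Then, $b=O(\log\log g)$, and $p_b=O(b^2)$ by Chebyshev's estimates. Thus, $f=O((\log g)^4)$ and $\sum p_l=O((\log\log g)^3)$. Put
$$B:=\bigl\lceil\sqrt{\log g}\,\bigr\rceil,\qquad M:=\Bigl\lceil\frac{g}{(B-2)f}\Bigr\rceil,\qquad h:=fM,\qquad n:=Bh .$$
We have
$$n-2h\ \ge\ g,\qquad n=g\,\bigl(1+O(1/B)\bigr).\tag{1}$$
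Next, let $r:=\lceil\log_3M\rceil$, $s:=r+1+b$, and
$$(v_1,\dots,v_s):=(\underbrace{3,\dots,3}_{r},B,p_1,\dots,p_b),\qquad (w_1,\dots,w_s):=(\underbrace{1,\dots,1}_{r},3,3,\dots,3).$$
Since $M\le g$, we find
$$c\ =\ 3\Bigl(r+B+\sum_l p_l\Bigr)\ \le\ 3\log_3g+O\bigl(\sqrt{\log g}\,\bigr).\tag{2}$$
Finally, set
$$R:=2Bc,\qquad S:=3nR^s .$$
We have $s=O(\log g)$ and $R=O((\log g)^{3/2})$. Therefore,
$$\log S=O(\log g\cdot\log\log g),\qquad \log\Delta=O\bigl((\log g)^2\log\log g\bigr).\tag{3}$$
In particular, for all $g$ beyond an absolute bound,
$$\Delta\ <\ 2^f\ \le\ q^f.\tag{4}$$
This means that Lemma 1.2.1 applies to the polynomials provided by Lemma 1.4.1.

4.2. **Construction of framings.**

**Proposition 4.2.1** (Existence)**.** *For $g$ beyond an absolute bound, every curve $C$ of genus $g$ has a framing.*

*Proof.* Since $n>h\ge g/B$, Section 1.1 provides closed points $x$ and $x'$ of degrees $n$ and $h$. Fix a $k$-isomorphism $\kappa(x)\cong\mathbb F_{q^n}$. By Riemann–Roch and (1),
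$$\dim_kH^0(x-x')\ \ge\ n-h+1-g\ >\ h.$$
A non-zero element of this space vanishes at $x'$. So, it is not constant, and its divisor of poles is $x$. Let $t$ be the inverse of such an element. Its divisor of zeros is $x$, and its divisor of poles has the form $D+x'$ with $D$ effective of degree $n-h$.

We have $H^0(D)=t\cdot H^0(x-x')$. Hence, no non-zero element of $H^0(D)$ vanishes at $x$. The image $U\subset\mathbb F_{q^n}$ of $H^0(D)$ under evaluation at $x$ therefore has at least $q^h$ elements. Moreover, by (1),
$$\deg(3D-x)=2n-3h\ge2g,$$
so that the evaluation map $H^0(3D)\to\mathbb F_{q^n}$ is surjective. It remains to find a point
$$\gamma\ \in\ U^r\times(\mathbb F_{q^n})^{1+b}$$
for which $(\varphi^i\gamma)_{i\in\mathbb Z/n\mathbb Z}$ is independent. We proceed in three steps.

*The first $r$ coordinates.* As $M\le3^r$, Corollary 1.3.2 gives an independent family of $M$ points in $\bar k^{\,r}$. Apply Lemma 1.4.1 to it, and then Lemma 1.2.1, using $\#U\ge q^{fM}$. We obtain $\zeta\in U^r$, such that $(\varphi^{fi}\zeta)_{0\le i<M}$ is independent. Applying powers of $\varphi$, we see that each of the $B$ families
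$$(\varphi^{fi}\zeta)_{aM\le i<(a+1)M},\qquad a=0,\dots,B-1,$$
is independent.

*The next coordinate.* Choose distinct elements $y_0,\dots,y_{B-1}\in\bar k$. Since $v_{r+1}=B$, Lemma 1.3.1 shows that
$$\bigl(\varphi^{fi}\zeta,\ y_{\lfloor i/M\rfloor}\bigr)_{0\le i<BM}$$
is independent. Take a polynomial for this family as in Lemma 1.4.1, and specialize the first $r$ coordinates of the $i$-th point to $\varphi^{fi}\zeta$. The result is a non-zero polynomial in the remaining $BM$ variables.

We have $\#\mathbb F_{q^n}=q^{fBM}$. By Lemma 1.2.1, there is an $\eta\in\mathbb F_{q^n}$, such that, with $\gamma_{(0)}:=(\zeta,\eta)$, the family $(\varphi^{fi}\gamma_{(0)})_{0\le i<n/f}$ is independent. Consequently, $(\varphi^i\gamma_{(0)})_{i\in I}$ is independent for every residue class $I\subset\mathbb Z/n\mathbb Z$ modulo $f$.

*The last $b$ coordinates.* For $l=1,\dots,b$, let $\theta_l$ generate $\mathbb F_{q^{p_l}}\subset\mathbb F_{q^n}$ over $k$, and set $\gamma_{(l)}:=(\gamma_{(l-1)},\theta_l)$. Put $f_l:=p_{l+1}\cdots p_b$, so that $f_0=f$ and $f_b=1$. We claim that $(\varphi^i\gamma_{(l)})_{i\in I}$ is independent for every residue class $I$ modulo $f_l$.

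For $l=0$, this has just been shown. For $l\geq1$, the last coordinate $\varphi^i\theta_l$ takes $p_l$ values on $I$. Its fibres are residue classes modulo $p_lf_l=f_{l-1}$. Thus, the claim follows by induction from Lemma 1.3.1. The point $\gamma:=\gamma_{(b)}$ has the required property. $\square$

4.3. **Curves with the same jet.**

**Proposition 4.3.1** (Small fibres)**.** *Fewer than $R^s$ isomorphism classes of curves of genus $g$ admit a framing with a given jet.*

*Proof.* Put $m:=R^s$, and suppose that $C_1,\dots,C_m$ are pairwise non-isomorphic curves of genus $g$, equipped with framings having the same jet. Let $\mathcal C$ be their disjoint union. The framings define a finite morphism $t\colon\mathcal C\to\mathbb P^1$ of degree $N:=mn$, rational functions $z_1,\dots,z_s$ on $\mathcal C$, and effective divisors $D$ and $x'$ on $\mathcal C$ with
$$t^*(\infty)=D+x',\qquad\deg x'=mh .$$
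We will construct an injection of vector bundles on $\mathbb P^1$ and estimate the length of its cokernel at $\infty$ and at $0$.

*A basis of monomials.* Let $E:=\prod_\mu k(C_\mu)$. By Remark 2.2.1, the ring $k(t)[X_1,\dots,X_s]$ surjects onto each factor. The kernels are distinct maximal ideals, because the curves are not isomorphic. So, this ring surjects onto $E$.

Go through the monomials in order of non-decreasing weighted degree. Keep a monomial whenever its image in $E$ is not in the $k(t)$-span of the images of the previous ones. This yields monomials $P_1,\dots,P_N$, of weighted degrees $\delta_1\le\dots\le\delta_N$, such that the $P_\lambda(z)$ form a basis of $E$. They have the following property.

$(*)$ *If $P$ is a monomial of weighted degree less than $\delta_\lambda$, then $P(z)$ is a $k(t)$-linear combination of $P_1(z),\dots,P_{\lambda-1}(z)$.*

The spans of the monomials of ordinary degree at most $0,1,2,\dots$ increase strictly until they fill up $E$. Hence, the monomials of ordinary degree less than $N$ span $E$. As all weights are at most $3$, we have
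$$\delta_\lambda\ \le\ 3N\ =\ S .$$

Now, $P_\lambda(z)\in H^0(\delta_\lambda D)\subset H^0(\delta_\lambda\, t^*(\infty))$. These functions define an injection
$$\bigoplus_{\lambda=1}^N\mathcal O_{\mathbb P^1}(-\delta_\lambda\cdot\infty)\ \longrightarrow\ t_*\mathcal O_{\mathcal C}$$
of vector bundles of rank $N$. The degree of the target is $m(1-g-n)\le0$. If $\ell_0$ and $\ell_\infty$ denote the lengths of the cokernel at $0$ and $\infty$, it follows that
$$\ell_0+\ell_\infty\ \le\ \sum_\lambda\delta_\lambda.\tag{5}$$

*The length at $\infty$.* Near $\infty$, the image of the $\lambda$-th summand is generated by $t^{-\delta_\lambda}P_\lambda(z)$. This function vanishes on the divisor $\delta_\lambda x'$.

Look at the quotient $t_*\mathcal O_{Rx'}$ of $t_*\mathcal O_{\mathcal C}$. It has length $Rmh$ and is annihilated by $t^{-R}$. The summands with $\delta_\lambda\ge R$ map to zero in it. There are at most $R^s$ other summands, and each of them has an image of length at most $R$. Therefore,
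$$\ell_\infty\ \ge\ R\,(mh-R^s)\ =\ Rm\,(h-1).\tag{6}$$

*The length at $0$.* Write $\Lambda:=\bar k[[t]]$. For $1\le\mu\le m$ and $i\in\mathbb Z/n\mathbb Z$, let $z^{\mu,i}\in\Lambda^s$ be obtained by expanding $(z_1,\dots,z_s)$ at the point $x$ of $C_\mu$ and applying $\varphi^i$. The isomorphism $\mathbb F_{q^n}[[t]]\otimes_{k[[t]]}\Lambda\cong\Lambda^n$ shows that
$$\ell_0\ =\ \operatorname{ord}_t\det\bigl(P_\lambda(z^{\mu,i})\bigr),$$
where the rows are indexed by $(\mu,i)$ and the columns by $\lambda$. Set $\xi^i:=z^{1,i}$. Since all the jets agree,
$$z^{\mu,i}_j\ \equiv\ \xi^i_j\pmod{t^{e_j}}\qquad\text{for all }\mu,i,j.\tag{7}$$

Define the ideals $\mathfrak a_\sigma(\xi^i)\subset\Lambda[X_1,\dots,X_s]$ by the same generators as in Section 1.3. For $\sigma\le S$, consider the map from the polynomials over $\Lambda$ of weighted degree less than $\sigma+c$ to
$$\bigoplus_{i\in\mathbb Z/n\mathbb Z}\Lambda[X_1,\dots,X_s]/\mathfrak a_\sigma(\xi^i).$$
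This is a map between free $\Lambda$-modules of finite rank. It is surjective modulo $t$, by the independence condition in the framing of $C_1$. By Nakayama's lemma, it is surjective.

Suppose $\delta_\lambda>c$, and take $\sigma:=\delta_\lambda-c\le S$. We find a polynomial $Q_\lambda$ over $\Lambda$, of weighted degree less than $\delta_\lambda$, with $P_\lambda-Q_\lambda\in\mathfrak a_\sigma(\xi^i)$ for all $i$. By (7),
$$\operatorname{ord}_t\,(P_\lambda-Q_\lambda)(z^{\mu,i})\ \ge\ \delta_\lambda-c\qquad\text{for all }\mu,i .$$
If $\delta_\lambda\le c$, the same inequality holds with $Q_\lambda:=0$.

By $(*)$, the column $(Q_\lambda(z^{\mu,i}))$ is a $\bar k((t))$-linear combination of the first $\lambda-1$ columns of our matrix. Replacing every $P_\lambda$ by $P_\lambda-Q_\lambda$ is thus a unitriangular column operation, and it does not change the determinant. We conclude that
$$\ell_0\ \ge\ \sum_\lambda\delta_\lambda-cmn.\tag{8}$$

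Together, (5), (6), and (8) give $R(h-1)\le cn$. But $cn=cBh=Rh/2$, so that $h\le2$. This is a contradiction. $\square$

4.4. **The count.** By Proposition 4.2.1, every curve of genus $g$ has a framing. There are at most $q^{nc}$ jets. By Proposition 4.3.1,
$$N_q(g)\ \le\ R^s\,q^{nc}.$$
From (1) and (2), we get
$$nc\ \le\ g\Bigl(1+O\bigl(1/\sqrt{\log g}\,\bigr)\Bigr)\Bigl(3\log_3g+O\bigl(\sqrt{\log g}\,\bigr)\Bigr)\ =\ 3g\log_3g+O\bigl(g\sqrt{\log g}\,\bigr).$$
By (3), $\log_q(R^s)=O(\log g\cdot\log\log g)$. This proves the first assertion of the theorem. The others follow from $2^{3g\log_3g}=g^{g\log_38}$ and $\log_38<1.893$. $\square$

## 5. Consequences and comparisons

5.1. **The trace formula.** Let $g\ge2$, and let $\ell$ be a prime not dividing $q$. The trace formula for stacks [2] reads
$$\sum_i(-1)^i\operatorname{tr}\bigl(\mathrm{Frob}_q\mid H^i_c(\mathcal M_g\otimes\bar k,\mathbb Q_\ell)\bigr)\ =\ \sum_{C}\frac1{\#\operatorname{Aut}_k(C)},$$
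where $C$ runs through the isomorphism classes of curves of genus $g$ over $k$. Denote this number by $T_q(g)$. It lies between $0$ and $N_q(g)$.

The stack $\mathcal M_g$ has a smooth normal crossings compactification over $\mathbb Z$ [6]. Its Betti numbers in characteristic $p$ therefore agree with those over $\mathbb C$. By [9], the Euler characteristic $e_g:=\sum_i(-1)^i\dim H^i(\mathcal M_g(\mathbb C),\mathbb Q)$ is asymptotic to $\zeta(1-2g)/(2-2g)$. In particular, $|e_g|=g^{(2+o(1))g}$. Since $2-\log_38>1/10$, our theorem has the following consequence.

**Corollary 5.1.1.** *For all sufficiently large $g$,*
$$0\ \le\ T_2(g)\ \le\ g^{-g/10}\,|e_g| .$$

The number $T_2(g)$ is a signed sum of at least $|e_g|$ Frobenius eigenvalues, each of complex absolute value at least $1$. The saving in the corollary is thus due entirely to cancellation.

*Remark* 5.1.2. The bound $N_q(g)\le g^{(2+o(1))g}$ from the introduction is obtained as follows. The moduli space of one-pointed curves has a decomposition into orbifold cells, indexed by ribbon graphs with one face (see [9]). There are $g^{(2+o(1))g}$ trivalent ones [3], and each of them has at most $2^{6g-3}$ contractions. This bounds the sum of the Betti numbers of $\mathcal M_{g,1}$, and hence that of $\mathcal M_g$. The Frobenius eigenvalues have absolute value at most $q^{3g-3}$, and $\#\operatorname{Aut}_k(C)=O(g^4)$ by [13]. None of this enters the proof of our theorem.

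5.2. **The work on number fields.** In [8], [5], and [11], a number field is recovered from the exact values of certain integers attached to a tuple of small generators. These integers are traces of monomials or coefficients of equations. The papers [5] and [11] use the Alexander–Hirschowitz theorem on double points for this purpose. For fields of degree $n$, they obtain exponents of order $(\log n)^3$ and $(\log n)^2$, respectively, in the discriminant.

In our problem, $n$ is comparable to $g$. An exponent of order $\log n$ only reproduces the shape of the bound of de Jong and Katz, and the result depends on the constant in front of it. For this reason, we record congruence classes of the generators, interpolate to high order, and use functions whose degree is only $(1+o(1))g$. The coordinates with $j>r$ compensate for the scarcity of such functions over a small field. They contribute only to the error term.
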